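\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\EE{\mathcal{E}}
\newcommand\GG{\mathcal{G}}
\newcommand\e{\varepsilon}
\newcommand\nt[1]{|\!|\!|#1|\!|\!|}
\newcommand\Tf{T_{\rm focus}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hypo}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the direction of scattered waves and the stabilization of the
critical Klein-Gordon equation beyond refocusing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the scattering operator of the energy critical wave equation on
$\R^3$ never sends a nonzero wave to a disjoint set of directions. This answers
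a question of C.~Laurent. We use it to stabilize the defocusing quintic
Klein-Gordon equation, for data of any size, on compact manifolds and in bounded
domains where geodesics are allowed to refocus before they meet the damping. On
the sphere $S^3$ and in the ball, exponential decay turns out to be equivalent
to the geometric control condition. The main idea is to treat the angle of a
rotation as an analytic parameter.
\end{abstract}

\noindent{\bf AMS subject classifications.} 93D15, 93B07, 35L71, 35P25

\tableofcontents

\section*{Introduction}

We are concerned with the decay of the solutions of
\begin{equation}\label{damped}
\left\{\begin{array}{l}
\partial_t^2u-\Delta u+u+|u|^4u+a(x)^2\partial_tu=0
\quad\text{on }[0,+\infty)\times M,\\
(u,\partial_tu)_{t=0}\in\EE=H^1_0(M)\times L^2(M).
\end{array}\right.
\end{equation}
Here $M$ is connected. It is either a compact Riemannian $3$-manifold without
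boundary, or the closure of a smooth bounded domain of $\R^3$ whose boundary has
no contact of infinite order with its tangent lines. In the second case we
impose the Dirichlet condition. The function $a\in C^\infty(M)$ is real and we
set $\omega=\{a\neq0\}$. The energy
\[
E(u)=\frac12\int_M\big(|\partial_tu|^2+|\nabla u|^2+|u|^2\big)+\frac16\int_M|u|^6
\]
satisfies $\frac{d}{dt}E(u)=-\|a\partial_tu\|_{L^2}^2$.

For the linear equation, exponential decay is equivalent to the geometric
control condition \cite{RT,BLR,Le}. After the work of Dehman, Lebeau and Zuazua
\cite{DLZ}, Joly and Laurent \cite{JL} showed that this condition suffices for
analytic subcritical nonlinearities. The critical power was treated on $\R^3$ by
Dehman and G\'erard \cite{DG}, and on manifolds without boundary by Laurent
\cite{L}; see \cite{CC} for Kelvin-Voigt damping in domains. The theorem of
\cite{L} has two restrictions. The data must be small in $L^2\times H^{-1}$, and
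the geodesics must meet $\omega$ before they refocus.

The second restriction reflects a nonlinear effect. Each time a high frequency
wave focuses at a point, it is transformed by the scattering operator of
\begin{equation}\label{flat}
\Box u+|u|^4u=0\quad\text{on }\R\times\R^3,
\end{equation}
as shown by Ibrahim \cite{I}. If this operator could redirect the wave entirely,
energy might travel from focus to focus and never enter $\omega$. Laurent
\cite[Remark 0.1]{L} describes this scenario on $S^3$, asks whether the
scattering operator can change the direction of light, and leaves open the decay
on $S^3$ under the geometric control condition. The difficulty is still present
in the recent scattering theory of Lafontaine and Laurent \cite{LL}, where
refocusing is excluded by assumption.

Our first result answers the question on $\R^3$. A free wave of finite energy
can be written
\[
v(t,x)=\int_{\R^3}\Big(b_1(\xi)e^{i(x\cdot\xi-t|\xi|)}
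+b_2(\xi)e^{-i(x\cdot\xi-t|\xi|)}\Big)d\xi ,
\]
and both plane waves travel in the direction $\xi/|\xi|$. We use the norm
$\|v\|^2=\int|\partial_tv|^2+|\nabla v|^2$. For $K\subset S^2$, let $\Pi_K$ be
the orthogonal projection which multiplies $b_1,b_2$ by
$\mathbf 1_K(\xi/|\xi|)$. The measure $\nu_v(K)=\|\Pi_Kv\|^2$ is absolutely
continuous. Its support $\Sigma(v)$ is the \emph{set of directions} of $v$. By
\cite{BG}, every finite energy solution $u$ of \eqref{flat} is asymptotic to
free waves $u^\pm$ as $t\to\pm\infty$.

\begin{theorem}\label{thmdir}
If $u$ is a nonzero finite energy solution of \eqref{flat}, then
\[
\Sigma(u^-)\cap\Sigma(u^+)\neq\emptyset .
\]
Moreover, let $O^-,O^+$ be two open sets covering $S^2$ and let $E_0>0$. There
exists $C>0$ such that every solution with energy at most $E_0$ satisfies
\begin{equation}\label{obsinf}
\|u^-\|\le C\big(\|\Pi_{O^-}u^-\|+\|\Pi_{O^+}u^+\|\big).
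\end{equation}
\end{theorem}

No smallness, symmetry or regularity is assumed. Conservation of momentum gives
the first assertion when the two sets are separated by a plane. It does not
prevent, for instance, two beams along $\pm e_1$ from being turned into two
beams along $\pm e_2$.

We now describe the geometry needed on $M$. For $x\in M$ and a unit vector
$\theta\in S_xM$, let $\gamma_{x,\theta}$ be the geodesic issued from
$(x,\theta)$. In a domain this means the generalized geodesic of Melrose and
Sj\"ostrand \cite{MS}. At a boundary point, a direction and its mirror image
define the same geodesic.

\begin{hypo}[Geometric control condition]\label{gcc}
For some $T_0>0$, every closed geodesic segment of length $T_0$ meets $\omega$.
\end{hypo}

As in \cite{L}, set $F_{x,y,t}=\{\theta\in S_xM:\gamma_{x,\theta}(t)=y\}$, and
let $\Tf$ be the infimum of the $t>0$ for which one of these sets has positive
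measure.

\begin{definition}\label{defnet}
Let $Z\subset M$. A direction $\theta\in S_xM$ is \emph{$Z$-free} if there are
$t>0$ and a neighborhood $O$ of $\theta$ such that
$\gamma_{x,\theta}(t)\in\omega$ and $O\cap F_{x,y,s}$ has measure zero for all
$y\in Z$ and $0<s\le t$.

A nonempty set $Z$ is a \emph{focal network} if, at every $x\in Z$, there is a
direction $\theta$ such that neither $\theta$ nor $-\theta$ is $Z$-free.
\end{definition}

Roughly speaking, each point of a focal network lies on a geodesic which
refocuses on the network \emph{on both sides} before it meets $\omega$.

\begin{theorem}\label{thmstab}
Suppose that Assumption \ref{gcc} holds and that there is no focal network.
Then, for every $E_0>0$, there exist $C,\kappa>0$ such that every strong
solution of \eqref{damped} with $E(u)(0)\le E_0$ is global and satisfies
\begin{equation}\label{decay}
E(u)(t)\le Ce^{-\kappa t}E(u)(0),\qquad t\ge0 .
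\end{equation}
\end{theorem}

\begin{cor}\label{corsph}
The conclusion of Theorem \ref{thmstab} holds if Assumption \ref{gcc} is
satisfied with $T_0\le2\Tf$. If $M$ is the round sphere $S^3$, a smooth quotient
of it, or a ball of $\R^3$, the conclusion holds if and only if Assumption
\ref{gcc} is satisfied.
\end{cor}

This settles the example left open in \cite{L}, where $\omega$ is a neighborhood
of $\{x_4=0,\ x_3\ge0\}$ in $S^3$. It does so for large data.

Let us explain the proof of Theorem \ref{thmdir}. If the two sets of directions
are disjoint, the incoming wave is entirely cancelled by the nonlinearity, and
is therefore determined by it. The source $f=|u|^4u$ then solves a closed
equation whose linearization is Fredholm. Since there is room between the two
sets, small rotations of $f$ solve the \emph{same} equation. They are thus
governed by an analytic differential equation in finite dimension. Hence $u^-$
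depends analytically on the angle of rotation, which is incompatible with a gap
in $\Sigma(u^-)$.

For Theorem \ref{thmstab}, we consider a sequence contradicting observability.
Its weak limit vanishes by unique continuation. At a point of concentration, we
extract a solution of \eqref{flat} and test it against linear concentrating
waves. It can neither emit energy in a free direction nor receive energy from
one. Theorem \ref{thmdir} then forces the concentration points to form a focal
network. This argument needs no profile decomposition past the first focus.

Several ingredients come from earlier work. The general scheme is that of
\cite{DG,L}, and concentrating waves were studied in \cite{BG,GG,I,L,LL}. The
use of a symmetry as a parameter in an implicit function theorem is a classical
way of proving analyticity, see \cite{An}. The reduction to finitely many modes
is due to Hale and Raugel \cite{HR}. It was applied to unique continuation for
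subcritical waves in \cite{JL} and by Laurent and Loyola \cite{LLo}, and
Proposition \ref{propuc} adapts their idea. The new point is to apply such an
argument to rotations of scattering data.

\begin{remark}
We do not prove that Assumption \ref{gcc} suffices in every geometry. Focal
networks are compatible with it: the two foci of a prolate ellipsoid form one
for suitable $\omega$. Our argument stops there because rotations do not commute
with the propagation from one focus to the next. We do not know whether
\eqref{decay} can fail in this situation.
\end{remark}

Section \ref{secprel} describes concentrating waves and proves uniform
Strichartz bounds. Section \ref{secrig} contains the analyticity lemma, Theorem
\ref{thmdir} and the unique continuation property. Section \ref{secstab} is
devoted to stabilization. A reader mainly interested in Theorem \ref{thmdir} may
go directly to Section \ref{secrig}.

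\subsection*{Notation}
Functions take values in $\mathbb C=\R^2$ and scalar products are real. We write
$P=\partial_t^2-\Delta+1$, $\beta(u)=|u|^4u$, $\vec u=(u,\partial_tu)$, and
$\langle\cdot,\cdot\rangle$ for the scalar product of the energy space. For an
interval $I$,
\[
S(I)=L^5(I,L^{10}),\qquad
\nt{u}_I=\|\vec u\|_{L^\infty(I,\EE)}+\|u\|_{L^4(I,L^{12})} .
\]
On $\R^3$ we replace $\EE$ by $\dot H^1\times L^2$. H\"older's inequality gives
\begin{equation}\label{interp}
\|\beta(u)\|_{L^1(I,L^2)}=\|u\|_{S(I)}^5
\le\|u\|_{L^\infty(I,L^6)}\|u\|_{L^4(I,L^{12})}^4 .
\end{equation}
A strong solution has $\vec u$ continuous in the energy space and $u$ locally in
$S$. Finally, $\Theta_j$ is the operator on free waves which multiplies
$b_1,b_2$ by $\xi_j/|\xi|$. The $\Theta_j$ are commuting selfadjoint operators,
$\sum_j\Theta_j^2=1$, and $\partial_t\Theta_jv=-\partial_jv$.

\section{Preliminaries}\label{secprel}

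\subsection{Known estimates}
The Strichartz estimates of \cite{Ka} and \cite[Theorem 1.1]{BSS} give, for
$t_0\in I$ and $I$ of bounded length,
\begin{equation}\label{stri}
\nt{u}_I\le C\big(\|\vec u(t_0)\|_\EE+\|Pu\|_{L^1(I,L^2)}\big).
\end{equation}
They hold for $\Box$ on $\R^3$ with $I=\R$. We use their standard consequences
for $Pu+\beta(u)=f$. Strong solutions exist locally, are unique, and extend as
long as their $S$ norm is finite. If $f=0$ and the linear evolution of the data
is small in $S(I)$, so is $u$. Finally, the following \emph{stability} property
holds. If $P\tilde u+\beta(\tilde u)=\tilde f$ and $\|\tilde u\|_{S(I)}\le A$,
and if
$\eta=\|\vec u(t_0)-\vec{\tilde u}(t_0)\|_\EE+\|f-\tilde f\|_{L^1L^2}$ is small
enough in terms of $A$, then $u$ exists on $I$ and
$\nt{u-\tilde u}_I\le C(A)\eta$.

Solutions of \eqref{flat} are global and are smooth when the data are in
$C_0^\infty$ \cite{SS}. Their norm $\nt{u}_\R$ is bounded in terms of the energy
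\cite{BG}.

Under Assumption \ref{gcc}, for every compact interval $J$ of length larger than
$T_0$, the observability estimate of \cite{RT,BLR,Le} and \eqref{stri} give
\begin{equation}\label{obslin}
\nt{u}_J\le C\big(\|a\partial_tu\|_{L^2(J\times M)}+\|Pu\|_{L^1(J,L^2)}\big).
\end{equation}

Set $e(\psi)=(|\partial_t\psi|^2+|\nabla\psi|^2)dx$. We use the invariance of
microlocal defect measures under the geodesic flow in the following form. See
\cite{G1} without boundary and \cite{Le,BL} with boundary. The convergence at
each time follows from the local energy identity.

\begin{prop}\label{propmeas}
Let $P\psi_n=0$ and $\vec\psi_n(0)\rightharpoonup0$ in $\EE$. After extraction,
there is a finite measure $\mu$ on the set of geodesics such that, whenever
$s_n\to s$, the measure $e(\psi_n)(s_n)$ converges weakly to the image of $\mu$
by $\gamma\mapsto\gamma(s)$.
\end{prop}

The next estimate says that the nonlinearity acts on a linear test wave only
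where both waves concentrate.

\begin{lemma}\label{lmpair}
Let $Pu+\beta(u)=f$ and $P\psi=0$ on $I=[t_1,t_2]$, with
$\nt{u}_I+\nt{\psi}_I\le A$. Then
\[
\big|\langle\vec u,\vec\psi\rangle(t_2)-\langle\vec u,\vec\psi\rangle(t_1)\big|
\le C(A)\Big(\big\||u||\psi|\big\|_{L^\infty(I,L^3)}^{1/2}
+\|f\|_{L^1(I,L^2)}\Big).
\]
The same holds on $\R^3$ with $\Box$ in place of $P$.
\end{lemma}

\begin{proof}
The derivative of $\langle\vec u,\vec\psi\rangle$ is
$\int(f-\beta(u))\cdot\partial_t\psi$. We integrate by parts in time, first for
smooth $\psi$ and then by density:
\[
\int_I\!\int\beta(u)\cdot\partial_t\psi
=\Big[\int\beta(u)\cdot\psi\Big]_{t_1}^{t_2}
-\int_I\!\int\beta'(u)\partial_tu\cdot\psi .
\]
It remains to use $\int|u|^5|\psi|\le\||u||\psi|\|_{L^3}\|u\|_{L^6}^4$ and
\[
\big\||u|^4|\psi|\big\|_{L^1L^2}\le\big\||u||\psi|\big\|_{L^\infty L^3}^{1/2}
\|u\|_{L^4L^{12}}^{7/2}\|\psi\|_{L^4L^{12}}^{1/2}.\qedhere
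\]
\end{proof}

\subsection{Concentrating waves}
Let $x\in M$. We fix coordinates $y$ centered at $x$, in which the metric is
Euclidean at the origin, and we identify $S_xM$ with $S^2$. If $x\in\partial M$
we take boundary normal coordinates, so that $M=\{y_3\ge0\}$ locally. We then
denote by $\sigma$ the reflection in $\{y_3=0\}$.

\begin{definition}
A \emph{frame} at $x$ is a sequence $(t_n,x_n,h_n)$, with $t_n$ bounded,
$x_n\to x$ and $h_n\to0^+$, such that either $d(x_n,\partial M)/h_n\to\infty$
(\emph{interior frame}) or $x_n\in\partial M$ (\emph{boundary frame}).
\end{definition}

In a boundary frame, functions on $M$ are extended as odd functions of $y_3$,
and functions on $\R^3$ are assumed to be odd unless otherwise stated. We set
\begin{align*}
D_nu(t,y)&=h_n^{1/2}u(t_n+h_nt,x_n+h_ny),\\
T_nU(t,y)&=\chi\Big(\frac{y-x_n}{\varrho_n}\Big)h_n^{-1/2}
U\Big(\frac{t-t_n}{h_n},\frac{y-x_n}{h_n}\Big).
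\end{align*}
Here $\chi$ is a radial cut-off function equal to $1$ near $0$, and
$h_n\ll\varrho_n\ll1$. For an interior frame we also require
$\varrho_n\ll d(x_n,\partial M)$. Let $J_n^\Lambda=\{|t-t_n|\le\Lambda h_n\}$.
For fixed $U$, another choice of $\varrho_n$ changes $T_nU$ by $o(1)$ in the
norm $\nt{\cdot}_{J_n^\Lambda}$.

\begin{lemma}\label{lmconc}
Let $\varphi_n\rightharpoonup0$ in $H^1_0(M)$ and
$|\varphi_n|^6dx\rightharpoonup m$.
\begin{enumerate}
\item[(i)] The measure $m$ is purely atomic. Its atoms are atoms of every weak
limit of $|\nabla\varphi_n|^2dx$.
\item[(ii)] If $m(\{x\})>0$, then after extraction there is a frame at $x$ in
which $D_n\varphi_n$ has a nonzero weak limit.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the lemma of Lions \cite{Li}. For (ii), we use G\'erard's theorem
\cite{G2}: a bounded sequence of $\dot H^1(\R^3)$ which does not tend to $0$ in
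$L^6$ has a nonzero weak limit after translations, dilations and extraction. We
apply it to $\chi(y/r_n)\varphi_n$, extended by zero outside $M$, where
$r_n\to0$ slowly. The centers and scales satisfy $|x_n|+h_n=O(r_n)$, and the
rescaled cut-off functions converge locally uniformly. So the limit of
$D_n\varphi_n$ is nonzero too. If $d(x_n,\partial M)/h_n$ is bounded, we replace
$x_n$ by its projection on $\partial M$.
\end{proof}

\begin{lemma}\label{lmflat}
Fix a frame.
\begin{enumerate}
\item[(i)] Let $u_n$ solve the equation in \eqref{damped}, possibly with $a=0$,
and let $\nt{u_n}_{[t_n-1,t_n+1]}$ be bounded. After extraction, $D_nu_n$
converges in $L^2_{loc}$ to a finite energy strong solution $U$ of \eqref{flat}.
At each time, its Cauchy data converge weakly to those of $U$.
\item[(ii)] Let $U$ be a free wave (resp.\ a solution of \eqref{flat}). Let
$U_n$ solve $PU_n=0$ (resp.\ $PU_n+\beta(U_n)=0$), with the same Cauchy data as
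$T_nU$ at time $t_n$. Then $\nt{U_n-T_nU}_{J_n^\Lambda}\to0$ for every
$\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The norms involved are scale invariant. The coefficients of the rescaled
equation converge to those of \eqref{flat}. The theorems of Rellich and Ascoli
give the convergences, and $\beta(D_nu_n)$ converges in $L^1_{loc}$ thanks to
the $L^6$ bound. The limit has $\beta(U)\in L^1L^2$, so it is a strong solution.

(ii) By density and stability, we may take the data of $U$ in $C_0^\infty$. Then
$U$ is smooth and compactly supported on $[-\Lambda,\Lambda]\times\R^3$. The
function $T_nU$ satisfies the boundary condition, and solves the equation on
$J_n^\Lambda$ up to an error $o(1)$ in $L^1L^2$. We conclude by stability.
\end{proof}

For a free wave $\psi$, the sequence $\psi_n$ given by (ii) is called the
\emph{concentrating wave} with profile $\psi$. We now describe it after the time
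of concentration. Related statements appear in \cite{I,GG,L,LL}. We give a proof
because we need to keep track of the directions, up to the boundary.

\begin{lemma}\label{lmoptic}
Let $\psi_n$ be a concentrating wave in a frame at $x$. Let $s_n\to s$ with
$s_n/h_n\to+\infty$.
\begin{enumerate}
\item[(i)] If $s=0$, then $\|\psi_n(t_n+s_n)\|_{L^6}\to0$.
\item[(ii)] If $s>0$, every weak limit of $e(\psi_n)(t_n+s_n)$ is at most $4$
times the image of $\nu_\psi$ by $\theta\mapsto\gamma_{x,\theta}(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $t_n=0$.

\emph{Step 1: $s=0$.} Choose $\varrho_n\ll s_n$. In coordinates, the linear
equation reads
\begin{equation}\label{coord}
\rho\,\partial_t^2\phi-\operatorname{div}(G\nabla\phi)+\rho\phi=0,
\qquad(\rho,G)(0)=(1,\mathrm{Id}).
\end{equation}
If $x\in\partial M$, we extend $\rho$ and $G$ as even functions of $y_3$. They
are Lipschitz. Since $G_{13}=G_{23}=0$, the equation is invariant by $\sigma$,
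and Dirichlet solutions are its odd solutions. For any free wave $\psi$, odd or
not, let $\phi_n[\psi]$ be the solution of \eqref{coord}, without boundary
condition, having the Cauchy data of $T_n\psi$. Then $\psi_n=\phi_n[\psi]$,
except for an interior frame at a boundary point, where
$\psi_n=\phi_n[\psi]-\phi_n[\psi]\circ\sigma$.

We rescale by setting
\[
\Phi_n[\psi](t,y)=s_n^{1/2}\phi_n[\psi](s_nt,x_n+s_ny),\qquad
W_n[\psi]=\nabla_{t,y}\Phi_n[\psi](1,\cdot).
\]
The rescaled coefficients, still denoted $(\rho,G)$, tend to $(1,\mathrm{Id})$
in $W^{1,\infty}_{loc}$. For $0\le t\le1$, $\Phi_n[\psi]$ is supported in
$|y|\le t+o(1)$. Given $\Phi=\Phi_n[\psi]$ and $\Phi'=\Phi_n[\psi']$, put
\[
b=\rho\,\Phi_t\cdot\Phi'_t+G\nabla\Phi\cdot\nabla\Phi'
+s_n^2\rho\,\Phi\cdot\Phi',\qquad
p=-\Phi_t\cdot\nabla\Phi'-\Phi'_t\cdot\nabla\Phi .
\]
The energy and momentum identities give
\[
\partial_tb+\operatorname{div}(Gp)=0,\qquad
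\Big|\frac d{dt}\int\rho\,p\Big|
\le C\big(\|\nabla\rho\|_{L^\infty}+\|\nabla G\|_{L^\infty}\big)=o(1),
\]
where the norms are taken on $|y|\le2$. At $t=0$ we have
$\int b\to\langle\psi,\psi'\rangle$, $\int y_jb\to0$ and
$\int p_j\to\langle\Theta_j\psi,\psi'\rangle$. Integrating up to $t=1$, we get
\[
(W_n[\psi],W_n[\psi'])_{L^2}\to\langle\psi,\psi'\rangle,\qquad
(y_jW_n[\psi],W_n[\psi'])_{L^2}\to\langle\Theta_j\psi,\psi'\rangle .
\]
Since $|y|\le1+o(1)$ on the supports, it follows that
\[
\limsup_n\sum_j\big\|y_jW_n[\psi]-W_n[\Theta_j\psi]\big\|_{L^2}^2
\le\|\psi\|^2-2\sum_j\|\Theta_j\psi\|^2+\sum_j\|\Theta_j\psi\|^2=0 .
\]
By induction, $q(y)W_n[\psi]-W_n[q(\Theta)\psi]\to0$ in $L^2$ for every
polynomial $q$. Hence $\int q|W_n[\psi]|^2\to\langle q(\Theta)\psi,\psi\rangle$,
that is,
\begin{equation}\label{sphere}
|W_n[\psi]|^2dy\rightharpoonup\nu_\psi ,
\end{equation}
where $\nu_\psi$ is viewed as a measure on the unit sphere of $\R^3$. This
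measure is singular with respect to $dy$, so $\Phi_n[\psi](1)\rightharpoonup0$.
It has no atom, so $\Phi_n[\psi](1)\to0$ in $L^6$ by Lemma \ref{lmconc}(i). This
proves (i).

\emph{Step 2: $s>0$.} Let $\mu$ be given by Proposition \ref{propmeas}. The
energy at time $0$ concentrates at $x$, so $\mu$ is carried by the geodesics
$\gamma_{x,\theta}$. We view it as a measure on $S^2$, carried by
$\{\theta_3\ge0\}$ if $x\in\partial M$. For these $\theta$, we have
$\gamma_{x,\theta}(\tau)/\tau\to\theta$ as $\tau\to0^+$. Therefore, if
$\tau_n\to0$ slowly enough, the image of $e(\psi_n)(\tau_n)$ by
$y\mapsto y/\tau_n$ converges to $\mu$. We may also require
$\tau_n\gg|x_n|+h_n$. Now apply \eqref{sphere} at the times $\tau_n$. We obtain
$\mu\le\nu_\psi$ if $x\notin\partial M$, and
$\mu\le2(\nu_\psi+\sigma_*\nu_\psi)$ if $x\in\partial M$. In the latter case
$\gamma_{x,\sigma\theta}=\gamma_{x,\theta}$. This proves (ii).
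\end{proof}

\subsection{Uniform Strichartz bounds}
Without boundary, the next result is in \cite{L}. In a domain, the global
existence theorem of \cite{BLP} does not provide a bound depending only on the
energy. We obtain one by induction on the energy, in the manner of
\cite{Bo,KM,LL}.

\begin{prop}\label{propbound}
For every $E_0$ there is $A$ such that every strong solution of \eqref{damped}
with $E(u)(0)\le E_0$ is global and satisfies $\nt{u}_{[t,t+1]}\le A$ for all
$t\ge0$.
\end{prop}

\begin{proof}
Suppose first that $a=0$. Call $E$ admissible if the solutions with energy at
most $E$ exist on $[-1,1]$ and are uniformly bounded in $S([-1,1])$. By the
small data theory and stability, the admissible values form an interval
$[0,E_c)$ with $E_c>0$. Assume $E_c<\infty$. There are solutions $u_n$ with
$E(u_n)\le E_c$ and intervals $I_n$ such that $\|u_n\|_{S(I_n)}\to\infty$. After
subdividing, we may assume $|I_n|\to0$. By \eqref{interp}, \eqref{stri} and a
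continuity argument, $\|u_n\|_{L^\infty(I_n,L^6)}$ is bounded from below. So,
after a translation in time, $0\in I_n$ and $\|u_n(0)\|_{L^6}\ge c>0$.

We pass to a subsequence and define undamped solutions $q_n$ as follows.
\begin{itemize}
\item If $\vec u_n(0)$ has a nonzero weak limit, $q_n=q$ is the solution with
these data.
\item Otherwise, Lemma \ref{lmconc} provides a frame with $t_n=0$ in which the
data of $D_nu_n$ converge weakly to $\vec Q(0)\ne0$. Let $Q$ solve \eqref{flat},
and let $q_n$ be the nonlinear solution attached to $Q$ by Lemma
\ref{lmflat}(ii).
\end{itemize}
Let $w_n$ be the undamped solution with data $\vec u_n(0)-\vec q_n(0)$. Weak
convergence and the Brezis-Lieb lemma give $E(u_n)=E(q_n)+E(w_n)+o(1)$. Hence
$\limsup E(w_n)<E_c$, and $w_n$ is bounded in $S([-1,1])$. We claim that $q_n$
is bounded in $S(I_n)$ and that
\begin{equation}\label{cross}
\big\||q_n|^4|w_n|+|q_n||w_n|^4\big\|_{L^1(I_n,L^2)}\to0 .
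\end{equation}
Stability then gives $\nt{u_n-q_n-w_n}_{I_n}\to0$, which is a contradiction.

In the first case the claim is clear, since $\|q\|_{S(I_n)}\to0$. In the second
case, let $\psi_n$ be the concentrating wave with profile $Q^+$. By Lemma
\ref{lmflat}(ii), the difference $\vec q_n-\vec\psi_n$ at time $\Lambda h_n$
tends to $0$ in $\EE$ when $n\to\infty$ and then $\Lambda\to\infty$. In the same
limit, $\psi_n$ tends to $0$ in $S(I_n\cap\{t\ge\Lambda h_n\})$, by Lemma
\ref{lmoptic}(i) and \eqref{interp}. Negative times are treated with $Q^-$. The
small data theory yields
\[
\lim_{\Lambda\to\infty}\limsup_n\|q_n\|_{S(I_n\setminus J_n^\Lambda)}=0 .
\]
On $J_n^\Lambda$ we may replace $q_n$ by $T_nQ$, and then approximate $Q$ in $S$
by a function of $C_0^\infty$. By Lemma \ref{lmflat}(i) and uniqueness,
$D_nw_n\to0$ in $L^2_{loc}$. By interpolation with $S$, it also tends to $0$
locally in $L^4L^8$. This proves the claim, so $E_c=\infty$.

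For general $a$, the energy does not increase. On an interval of length $\tau$,
the term $a^2\partial_tu$ is thus $O(\tau E_0^{1/2})$ in $L^1L^2$. Stability
applies for some $\tau$ depending only on $E_0$, and we iterate.
\end{proof}

\section{Rigidity}\label{secrig}

\subsection{Analyticity along a flow}
Let $J$ be an interval, let $X$ be $M$ or $\R^3$, and let $Y=L^1(J,L^2(X))$.
Distributions and local spaces refer to the interior of $J\times X$.

\begin{lemma}\label{lmanal}
Let $\GG$ be a bounded linear map from $Y$ to $S(J)\cap H^1_{loc}$, and let $V$
be a smooth vector field. Let $\e\mapsto f_\e$ be a continuous curve in $Y$,
defined on an open interval, such that
\[
f_\e=\beta(\GG f_\e),\qquad
\partial_\e f_\e=Vf_\e\quad\text{in }\mathcal D'.
\]
Then $\e\mapsto f_\e$ is real analytic with values in $Y$.
\end{lemma}

\begin{proof}
We work near $\e=0$. The map $\Psi(f)=f-\beta(\GG f)$ is a continuous real
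polynomial map on $Y$. Its derivative at $f_0$ is $1-K$, where
$Kf=\beta'(\GG f_0)\GG f$. The matrix $\beta'(\GG f_0)$ belongs to
$L^{5/4}L^{5/2}$, so it is a limit in this space of matrices in $C_0^\infty$. By
H\"older's inequality, the corresponding operators converge to $K$ in norm. They
are compact by Rellich's theorem. Thus $K$ is compact and $1-K$ is Fredholm.

Let $\pi$ be a bounded projection onto the range of $1-K$, and let
$m=\dim\ker(1-K)$. Test functions separate the elements of $Y$. So we can choose
$\varphi_1,\dots,\varphi_m\in C_0^\infty$ such that
$\ell(f)=(\int f\cdot\varphi_j)_j$ is an isomorphism from $\ker(1-K)$ onto
$\R^m$. The map $(\pi\Psi,\ell)$ has an invertible derivative at $f_0$. By the
analytic inverse function theorem, there is an analytic map $H$ such that every
zero of $\Psi$ near $f_0$ satisfies $f=H(\ell(f))$.

Set $z(\e)=\ell(f_\e)$. This curve is $C^1$, and
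\[
z_j'(\e)=\int f_\e\cdot{}^tV\varphi_j=\int H(z(\e))\cdot{}^tV\varphi_j .
\]
This is an analytic differential equation in $\R^m$. Hence $z$ is analytic, and
so is $f_\e=H(z(\e))$.
\end{proof}

\subsection{The direction of scattered waves}

\begin{proof}[Proof of Theorem \ref{thmdir}]
For $f\in Y=L^1(\R,L^2(\R^3))$, set
\[
\mathcal Df(t)=\int_{-\infty}^t\frac{\sin((t-s)|D|)}{|D|}f(s)\,ds,\qquad
\mathcal Rf(t)=\int_{\R}\frac{\sin((t-s)|D|)}{|D|}f(s)\,ds .
\]
The map $\mathcal R$ is bounded from $Y$ to the space of free waves. If $u$
solves \eqref{flat} and $f=\beta(u)$, then
\begin{equation}\label{duh}
u=u^--\mathcal Df,\qquad u^+=u^--\mathcal Rf .
\end{equation}
If $u^-=0$, Strichartz estimates give $\|u\|_{S}\le C\|u\|_S^5$ on every
half-line $(-\infty,t]$, and so $u=0$. The same is true if $u^+=0$. Thus, for
$u\neq0$, both sets $\Sigma(u^\pm)$ are nonempty.

Assume that they are disjoint. Choose an open set $O\supset\Sigma(u^-)$ whose
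closure does not meet $\Sigma(u^+)$. Let $B$ be an antisymmetric matrix. We put
$u_\e(t,x)=u(t,e^{\e B}x)$ and define $f_\e$, $u_\e^\pm$ in the same way. These
functions still satisfy \eqref{duh}. For small $\e$, we have
$\Pi_Ou_\e^-=u_\e^-$ and $\Pi_Ou_\e^+=0$. Applying $\Pi_O$ to the second
identity in \eqref{duh}, we find
\[
u_\e^-=\Pi_O\mathcal Rf_\e,\qquad\text{hence}\qquad
f_\e=\beta(\GG f_\e)\quad\text{with}\quad\GG=\Pi_O\mathcal R-\mathcal D .
\]
The operator $\GG$ does not depend on $\e$. By the Strichartz and energy
estimates, it is bounded from $Y$ to $S(\R)\cap H^1_{loc}$. Rotations act
strongly continuously on $Y$, so Lemma \ref{lmanal} applies with
$V=Bx\cdot\nabla$. It shows that $\e\mapsto u_\e^-$ is analytic near $0$, with
values in the space of free waves. By the group property, it is analytic on
$\R$.

Since $\Sigma(u^-)\neq S^2$, there is an open cap $K$ whose closure does not
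meet $\Sigma(u^-)$. We have $\Pi_Ku_\e^-=0$ for small $\e$, hence for all $\e$.
Every rotation is of the form $e^{\e B}$, and the rotated copies of $K$ cover
$S^2$. Therefore $u^-=0$, a contradiction. This proves the first assertion.

Suppose now that \eqref{obsinf} fails. There are nonzero solutions $u_n$ with
energy at most $E_0$ such that
\begin{equation}\label{contr}
\|\Pi_{O^-}u_n^-\|+\|\Pi_{O^+}u_n^+\|=o(\|u_n^-\|).
\end{equation}
We claim that $\|u_n\|_{L^\infty(\R,L^6)}\to0$. Space-time translations and
dilations preserve \eqref{contr}. So, if the claim is false, we may assume by
\cite{G2} that $\vec u_n(t)\rightharpoonup\vec U(t)$ for every $t$, where $U$ is
a nonzero solution of \eqref{flat}. Let $\psi$ be a free wave. Lemma
\ref{lmpair} gives, uniformly in $n$,
\[
\big|\langle u_n^\pm,\psi\rangle
-\langle\vec u_n,\vec\psi\rangle(\pm\Lambda)\big|
\le C\sup_{|t|\ge\Lambda}\|\psi(t)\|_{L^6}^{1/2},
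\]
and the right-hand side tends to $0$ as $\Lambda\to\infty$. Hence
$u_n^\pm\rightharpoonup U^\pm$. By \eqref{contr},
$\Sigma(U^\pm)\subset S^2\setminus O^\pm$. These two sets are disjoint, which
contradicts the first assertion.

By the claim and \eqref{interp}, $\|u_n\|_{S(\R)}\to0$. Then \eqref{duh} gives
$\|u_n\|_{S(\R)}\le C\|u_n^-\|$ and $\|u_n^+-u_n^-\|=o(\|u_n^-\|)$. Since
$\|u_n^-\|\le\|\Pi_{O^-}u_n^-\|+\|\Pi_{O^+}u_n^-\|$, this contradicts
\eqref{contr}.
\end{proof}

\begin{remark}
The sign of the nonlinearity plays no role in the first assertion. It also holds
for the solutions of the focusing equation which belong to $S(\R)$.
\end{remark}

\subsection{Unique continuation}
With time translations in place of rotations, Lemma \ref{lmanal} gives the
property which is called the missing theorem in \cite{L}. We need it to remove
the smallness assumption.

\begin{prop}\label{propuc}
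Suppose that Assumption \ref{gcc} holds and let $T>T_0$. If $u$ is a strong
solution of $Pu+\beta(u)=0$ on $[0,T]$ and $a\partial_tu=0$, then $u=0$.
\end{prop}

\begin{proof}
Let $J=[0,T']$ with $T_0<T'<T$. For $f\in Y$, let $\GG f$ be the solution of
$Pw=-f$ on $J$ which minimizes $\|a\partial_tw\|_{L^2(J\times M)}$. By
\eqref{obslin}, this least squares problem has a unique solution, and $\GG$ is
linear and bounded for the norm $\nt{\cdot}_J$. For $0<\e<T-T'$, set
$u_\e=u(\cdot+\e)$ and $f_\e=\beta(u_\e)$. Since $a\partial_tu_\e=0$, we have
$u_\e=\GG f_\e$. By Lemma \ref{lmanal} with $V=\partial_t$, $f_\e$ is analytic
in $Y$ and $u_\e$ is analytic in $C(J,H^1_0)$.

The identity $(1-\Delta)u_\e=-\partial_\e^2u_\e-f_\e$ shows that $u_\e$ is
analytic in $L^1(J,H^2)$. So is $\partial_tu_\e=\partial_\e u_\e$, and therefore
$u_\e$ is analytic in $C(J,H^2)$. Thus, near any $t_0\in(0,T-T')$, the map
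$t\mapsto u(t)$ extends holomorphically with values in
$H^2(M,\mathbb C^2)\subset L^\infty$. Here the target $\R^2$ and the polynomial
$\beta$ have been complexified.

The function $W(s,x)=\partial_tu(t_0+is,x)$ satisfies, for small $|s|$,
\[
(\partial_s^2+\Delta)W=W+\beta'(u(t_0+is))W .
\]
Hence $|(\partial_s^2+\Delta)W|\le C|W|$. Moreover $W=0$ for $x\in\omega$. By
Aronszajn's theorem \cite{Ar}, $W=0$. So $u$ is stationary on $(0,T-T')$.
Multiplying the equation by $u$ gives $u=0$ there, and then on $[0,T]$ by
uniqueness.
\end{proof}

\section{Stabilization}\label{secstab}

\subsection{Concentration points of undamped sequences}

\begin{prop}\label{propnet}
Suppose that Assumption \ref{gcc} holds. Let $u_n$ solve the equation in
\eqref{damped} on $[-n,n]$, with bounded energy and
$\|a\partial_tu_n\|_{L^2([-n,n]\times M)}\to0$. Let $Z$ be the set of the points
which are atoms of a weak limit of $|u_n(t_n)|^6dx$, for some subsequence and
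some bounded sequence $t_n$. Then $u_n\to0$ in $C_{loc}(\R,L^2)$, and $Z$ is
either empty or a focal network.
\end{prop}

\begin{proof}
By Proposition \ref{propbound}, $\nt{u_n}_I$ is bounded for every bounded
interval $I$. Any weak limit $u$ is therefore a strong solution of
$Pu+\beta(u)=0$ with $a\partial_tu=0$. It vanishes by Proposition \ref{propuc},
and the first assertion follows by compactness.

Let $x\in Z$. By Lemmas \ref{lmconc} and \ref{lmflat}, after extraction there is
a frame at $x$ in which $D_nu_n$ converges to a nonzero solution $U$ of
\eqref{flat}. We shall prove that
\begin{equation}\label{free}
\theta\text{ is $Z$-free}\ \Longrightarrow\ \theta\notin\Sigma(U^+),
\qquad
-\theta\text{ is $Z$-free}\ \Longrightarrow\ \theta\notin\Sigma(U^-).
\end{equation}
Theorem \ref{thmdir} provides $\theta\in\Sigma(U^-)\cap\Sigma(U^+)$. By
\eqref{free}, neither $\theta$ nor $-\theta$ is $Z$-free, which is the desired
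conclusion. The second implication follows from the first by reversing time,
since the sign of the damping is not used below.

Let $\theta$ be $Z$-free, with time $\tau$ and neighborhood $O$ as in Definition
\ref{defnet}. After shrinking $O$, we can find $\delta\in(0,\tau)$ such that
\[
K=\{\gamma_{x,\theta'}(s):\theta'\in\overline O,\ \tau-\delta\le s\le\tau\}
\]
is a compact subset of $\omega$. If $x\in\partial M$, we replace $O$ by
$O\cup\sigma O$, which preserves these properties. Set $\psi=\Pi_OU^+$. It is
odd in the case of a boundary frame. Let $\psi_n$ be the concentrating wave with
profile $\psi$, and let
\[
B_n(s)=\langle\vec u_n,\vec\psi_n\rangle(t_n+s).
\]
We compute $B_n$ near the focus, between the focus and $\omega$, and in
$\omega$.

\emph{Step 1: near the focus.} By Lemma \ref{lmflat},
$B_n(\Lambda h_n)\to c\langle\vec U,\vec\psi\rangle(\Lambda)$, where $c=1$ for
an interior frame and $c=1/2$ for a boundary frame. Hence
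\begin{equation}\label{step1}
\lim_{\Lambda\to\infty}\lim_nB_n(\Lambda h_n)
=c\langle U^+,\psi\rangle=c\|\psi\|^2 .
\end{equation}

\emph{Step 2: between the focus and $\omega$.} Let $s_n\to s\in[0,\tau]$ along a
subsequence, with $s_n/h_n\to\infty$. We claim that
\begin{equation}\label{prod}
\big\||u_n||\psi_n|(t_n+s_n)\big\|_{L^3}\to0 .
\end{equation}
If $s=0$, this follows from Lemma \ref{lmoptic}(i). If $s>0$, let $m$ and $m'$
be weak limits of $|u_n|^6dx$ and $|\psi_n|^6dx$ at time $t_n+s_n$. Both are
purely atomic by Lemma \ref{lmconc}, and the atoms of $m$ lie in $Z$. If $y$ is
an atom of $m'$, Lemmas \ref{lmconc} and \ref{lmoptic}(ii) give
$\nu_\psi(F_{x,y,s})>0$. Since $\nu_\psi$ is absolutely continuous and carried
by $O$, this forces $y\notin Z$. So $m$ and $m'$ are mutually singular. There is
then a continuous $0\le\zeta\le1$ with $\int\zeta\,dm+\int(1-\zeta)dm'$
arbitrarily small. The Cauchy-Schwarz inequality, applied to
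$\int\zeta|u_n|^3|\psi_n|^3$ and to $\int(1-\zeta)|u_n|^3|\psi_n|^3$, gives
\eqref{prod}.

We now apply Lemma \ref{lmpair} with $f=-a^2\partial_tu_n$. By \eqref{prod} and
a diagonal argument,
\begin{equation}\label{step2}
\lim_{\Lambda\to\infty}\limsup_n\sup_{\Lambda h_n\le s\le\tau}
|B_n(s)-B_n(\Lambda h_n)|=0 .
\end{equation}

\emph{Step 3: in $\omega$.} Take $\eta\in C_0^\infty((\tau-\delta,\tau))$ with
$\int\eta=1$. Using $P\psi_n=0$ and integrating by parts in time, we get
\[
\int\eta B_n\,ds
=2\iint\eta\,\partial_tu_n\cdot\partial_t\psi_n
+\iint\eta'\,u_n\cdot\partial_t\psi_n ,
\]
where the waves are evaluated at time $t_n+s$. The last term tends to $0$
because $u_n\to0$ in $L^2$. On a neighborhood of $K$ where $|a|$ is bounded from
below, $\partial_tu_n\to0$ in $L^2$. Outside this neighborhood,
$\partial_t\psi_n\to0$ in $L^2$ for $s\in[\tau-\delta,\tau]$, by Lemma
\ref{lmoptic}(ii). Therefore $\int\eta B_n\to0$.

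Together with \eqref{step1} and \eqref{step2}, this gives $\Pi_OU^+=0$. This
proves \eqref{free}.
\end{proof}

\subsection{Observability and exponential decay}

\begin{proof}[Proof of Theorem \ref{thmstab}]
Global existence is given by Proposition \ref{propbound}. We show that there are
$T,C>0$ such that every solution with $E(u)(0)\le E_0$ satisfies
\begin{equation}\label{obs}
E(u)(0)\le C\int_0^T\|a\partial_tu\|_{L^2}^2\,dt .
\end{equation}
This gives $E(u)(T)\le(1-1/C)E(u)(0)$, and \eqref{decay} follows by iteration.

If \eqref{obs} fails for all $T$ and $C$, there are solutions $u_n$ on $[-n,n]$
such that
\[
0<E_n:=E(u_n)(-n)\le E_0,\qquad
\int_{-n}^n\|a\partial_tu_n\|_{L^2}^2\,dt\le E_n/n .
\]
In particular, $E(u_n)(0)\ge E_n/2$ for $n\ge2$. There is no focal network, so
the set $Z$ of Proposition \ref{propnet} is empty. Let $J=[0,T_0+1]$. By Lemma
\ref{lmconc}(i), $\|u_n\|_{L^\infty(J,L^6)}\to0$. Then \eqref{interp} and
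Proposition \ref{propbound} give $\|\beta(u_n)\|_{L^1(J,L^2)}=o(\nt{u_n}_J)$.
The linear estimate \eqref{obslin} becomes
\[
\nt{u_n}_J\le C(E_n/n)^{1/2}+o(\nt{u_n}_J).
\]
On the other hand, $E_n\le2E(u_n)(0)\le C(E_0)\nt{u_n}_J^2$. This is a
contradiction for large $n$.
\end{proof}

\subsection{The sphere and the ball}

\begin{proof}[Proof of Corollary \ref{corsph}]
Suppose that $T_0\le2\Tf$ and let $\theta\in S_xM$. Since $\omega$ is open,
$\gamma_{x,\theta}(t)\in\omega$ for some $t$ with $0<|t|<\Tf$. Thus $\theta$ or
$-\theta$ is $Z$-free for every $Z$, and there is no focal network.

On $S^3$ and its quotients, $\Tf=\pi$ and all geodesics are $2\pi$-periodic. So
Assumption \ref{gcc}, when it holds, holds with $T_0=2\pi$.

Consider the unit ball and let $x\ne0$. The quantity $p=|x\wedge\theta|$ is
conserved along the geodesic, and its chords have length $2\sqrt{1-p^2}$. If
$\theta\in F_{x,y,t}$ is not a gliding direction, then for some integer $k$ and
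some choice of signs,
\[
t=2k\sqrt{1-p^2}\pm\sqrt{|y|^2-p^2}\pm\sqrt{|x|^2-p^2}.
\]
If $y=0$, then $p=0$. Otherwise, recall that the constant function $1$ and the
functions $\sqrt{c-p^2}$, for distinct values of $c>0$, are linearly
independent. As $t>0$, analyticity shows that the equation has only countably
many solutions $p$. In both cases $F_{x,y,t}$ has measure zero. Under Assumption
\ref{gcc}, every direction at $x$ is therefore $Z$-free for every $Z$.

At the center, $F_{0,y,t}$ has measure zero for $0<t<2$. Each diameter is a
periodic geodesic, so it meets $\omega$. Hence $\theta$ or $-\theta$ reaches
$\omega$ in a time at most $1$, and is $Z$-free for every $Z$. Again there is no
focal network.

Conversely, \eqref{decay} applied to data tending to zero gives the exponential
decay of the linear damped equation. This implies Assumption \ref{gcc}, see
\cite{Le}.
\end{proof}

\end{document}
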